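# Level-one Yangian symmetry of planar $\mathcal N=4$ super-Yang–Mills theory to all orders

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the planar dilatation operator of $\mathcal N=4$ super-Yang–Mills theory commutes, up to boundary terms, with bilocal level-one generators of the Yangian of $\mathfrak{psu}(2,2|4)$. This holds on the full spin chain and to all orders in the 't Hooft coupling, and the generators transform in the adjoint representation of the quantum-corrected superconformal algebra. The spin chain is constructed from renormalised Feynman graphs, and integrability is not assumed at any order. We obtain a level-one generator as a superconformal descendant of the bilocal operator that implements an R-symmetry twist, whose effect on planar graphs is known exactly. The only possible anomaly is then a marginal operator in a half-BPS multiplet and in the adjoint representation of the R-symmetry, and no suitable operator exists. The vanishing of the $\beta$ function is the only non-renormalisation theorem that enters.

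## 1. Introduction

The spectrum of local operators in planar $\mathcal N=4$ super-Yang–Mills theory is computed with the methods of integrable systems [1]. Single-trace operators are viewed as states of a spin chain whose Hamiltonian is the dilatation operator. This Hamiltonian is integrable at one loop [2], and was conjectured in [3] to remain so at every order. The symmetry held responsible is the Yangian of the superconformal algebra, which adds to each superconformal generator a bilocal partner, its level-one generator. Dolan, Nappi and Witten [4] showed that these partners commute with the one-loop dilatation operator up to boundary terms. Corrected generators were later found at two loops in the $\mathfrak{su}(2)$ and $\mathfrak{su}(2|1)$ sectors [5], and for long-range $\mathfrak{gl}(n)$ chains that are integrable by assumption [6]. Integrability itself was confirmed to three loops in closed sectors [7], and Beisert, Garus and Rosso [8] established the Yangian invariance of the classical action.

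However, it has remained open whether the level-one generators survive renormalisation to all orders. Beisert and Garus [9] tested level-one identities on several correlation functions, gave an argument against an anomaly, and asked whether cohomological conditions exclude one. For local symmetries such questions are answered by anomalous Ward identities and their consistency conditions [10, 11], and a cohomological argument has also been given for the charges on the string worldsheet [12]. But a level-one generator is not a derivation and exists only in the planar limit, so these identities do not apply to it. Planar equivalence theorems [13, 14] do control bilocal expressions, but only for symmetries that act linearly and close off shell. The supersymmetries that enter every level-one generator are not of this kind.

We avoid this difficulty by starting from a bilocal operator made of two R-symmetry generators. It produces a deformation of the $\beta$ type [15], to which planar equivalence applies, and ordinary Ward identities then carry this information to its superconformal descendants. Bedoya, Beviláqua, Mikhailov and Rivelles [16] found on the worldsheet that such deformations are labelled by antisymmetric tensors of the superconformal algebra, modulo a copy of the adjoint representation. We show that this copy consists of descendants of the R-symmetry twist, and that they are conserved in the gauge theory. Our results are:

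- The all-order representation of the superconformal algebra by local spin chain operators, Theorems 5 and 6.
- The exact action of an R-symmetry twist on this representation, Theorem 7.
- The existence of level-one generators in the adjoint representation, commuting with the dilatation operator up to boundary terms, Theorem 8.

We also prove the following statements, which are largely known but are needed in a specific form:

- The local BRST cohomology of the free theory, Theorem 1.
- A graph-by-graph anomalous Ward identity and its form for linear symmetries, Theorems 2 and 3.
- The absence of superconformal anomalies, given the vanishing of the $\beta$ function, Theorem 4.

## 2. Perturbative $\mathcal N=4$ super-Yang–Mills theory

We work on Euclidean $\mathbb R^4$, with complexified fields and formal power series in the coupling. Commutators are graded and Koszul signs are understood. Formulas are written for even arguments, and odd ones are recovered with auxiliary Grassmann parameters.

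The complexified superconformal algebra $\mathfrak g=\mathfrak{psl}(4|4)$ consists of the supertraceless combinations of matrix units, modulo $\sum_I E_{II}$, with
$$[E_{IJ},E_{KL}]=\delta_{JK}E_{IL}-(-1)^{(|I|+|J|)(|K|+|L|)}\delta_{LI}E_{KJ}. \tag{1}$$
An index is either even, $i\in\{1,2,3,4\}$, or one of four odd indices $\alpha$. The even part $\mathfrak g_0$ is the sum of the R-symmetry algebra $\mathfrak r$, given by the $E_{ij}$, and the conformal algebra $\mathfrak c$, given by the $E_{\alpha\beta}$. The $E_{i\alpha}$ span $\mathfrak g_+$ and the $E_{\alpha i}$ span $\mathfrak g_-$. The Killing form vanishes, so the quadratic Casimir operator $C_2$ is zero on the adjoint representation. Dual to the bracket is an equivariant map $\delta\colon\mathfrak g\to\Lambda^2\mathfrak g$, which we normalise by
$$\delta(E_{14})=\sum_K(-1)^{|K|}E_{1K}\wedge E_{K4}. \tag{2}$$

The *weight* of a generator is the amount by which it lowers the dimension. It is $-1$ for the translations $\mathrm P$, $-\frac12$ for $\mathrm Q,\bar{\mathrm Q}$, zero for the dilatation $\mathrm D$, the rotations and $\mathfrak r$, $\frac12$ for $\mathrm S,\bar{\mathrm S}$, and $1$ for $\mathrm K$. The generators $E_{i\alpha}$ and $E_{\alpha j}$ have opposite weights. We write $\mathfrak k$ for the sum of $\mathfrak r$ and the rotations, and $\mathfrak m$ for the sum of $\mathfrak k$ and the translations.

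The gauge group is $SU(N)$. The fields $\Phi$ are the traceless matrices $A_\mu,\phi,\psi,\bar\psi$, the ghost $c$ of dimension $0$, and $\bar c,b$ of dimension $2$. Antifields have dimension $[\Phi^\ddagger]=4-[\Phi]$. A *letter* is a derivative, of any order, of a field or antifield with the colour indices removed. Let $W$ be the span of all letters except the undifferentiated ghost. Every letter in $W$ has dimension at least $1$. Charge conjugation $\mathsf C\colon\Phi\mapsto-\Phi^{\mathsf T}$ reverses a word of $n$ letters and multiplies it by $(-1)^n$.

Local functionals are sums of terms $\int f\operatorname{tr}w_1\cdots\operatorname{tr}w_k$ with words $w_j$ and polynomials $f(x)$, modulo total derivatives and constants. Each trace has at least two letters. The weight of such a term is $4+\deg f-\sum_j[w_j]$. A functional is *basic* if it has a density made of letters in $W$. In ghost number at most $1$, this is equivalent to invariance under constant shifts $c\to c+\theta$. Indeed, each term then contains a letter of a field other than $c$, and removing its derivatives by partial integration makes the density unique.

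We introduce constant ghosts $\xi^a$ for $\mathfrak g$, of opposite weights, with Chevalley–Eilenberg differential $d_{\mathfrak g}$. The superconformal transformations close up to gauge transformations and Dirac equations, and there is a $\mathsf C$-even single-trace solution of weight zero of
$$\tfrac12(S_{\rm cl},S_{\rm cl})+d_{\mathfrak g}S_{\rm cl}=0, \tag{3}$$
in which $c$ and the ghosts of $\mathfrak g_0$ couple to the usual linear transformations [17]. We add the trivial pair in the covariant form $\mathsf s\bar c=b+g[c,\bar c]+\mathcal L_\xi\bar c$, where $\mathcal L_\xi$ is the conformal Lie derivative, and fix the Feynman gauge. For a linear transformation $X$ of the fields let $H_X=\int\Phi^\ddagger X\Phi$. Since the gauge-fixing fermion is invariant under $\mathfrak m$, $\mathrm D$ and rigid colour rotations,
$$\partial S_{\rm cl}/\partial\xi^k=H_k\quad(k\in\mathfrak m\oplus\mathbb C\mathrm D),\qquad \partial_\theta S_{\rm cl}=gH_\theta. \tag{4}$$
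Here $g^2$ is the 't Hooft coupling. The fields are normalised such that $\hbar=1/N$ and an $\ell$-loop term with $n$ letters carries $g^{n-2+2\ell}$.

Let $S_0$ be the quadratic part of $S_{\rm cl}$ at $\xi=0$, and $\mathsf s_0=(S_0,\cdot)$. The cohomology of $\mathsf s_0$ on $W$ is the space $V$ of on-shell derivatives of $\phi,\psi,\bar\psi,F_{\mu\nu}$, in ghost number zero [18]. The free theory acts on $V$ by the unitary field-strength representation of $\mathfrak g$ [19].

**Theorem 1.** *Let $\mathcal F_n$ be the basic functionals with $n\ge2$ letters and a fixed trace structure, $\mathcal O\subset V^{\otimes n}$ the corresponding space of operators, and $H^k=H^k(\mathcal F_n,\mathsf s_0)$.*

1. *$H^k=0$ for $k\le-2$. The space $H^{-1}$ consists of the charges of conserved currents in $\mathcal O$, and vanishes for $n\ge3$. The space $H^1$ is $\mathsf C$-odd.*
2. *$H^0$ is spanned by the $\int fO$ with conformal primaries $O\in\mathcal O$. For $n\ge3$ there are no relations. For $n=2$ the only relations are the conservation laws and $\int\operatorname{tr}F\wedge F=0$.*
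3. *$C_2$ is diagonalisable on $H^{-1}$ and $H^0$. Its kernel comes from the half-BPS multiplets, whose primary has dimension $n$, R-symmetry representation $[0,n,0]$ and $\mathsf C$-parity $(-1)^n$.*

*Proof.* Let $\Omega$ be the complex of differential forms with polynomial coefficients and values in basic densities. We treat the letters as distinguishable, and take invariants under a finite group afterwards.

The letters of each field form a free module over $\mathbb C[\partial]$, except for those of $c$, which form the kernel $\mathfrak n$ of $\mathbb C[\partial]\to\mathbb C$. If one tensor factor is free, the product is free with respect to the total derivative, and $\Omega^0\to\dots\to\Omega^4\to\mathcal F_n\to0$ is exact. If all factors are $\mathfrak n$, we apply $0\to\mathfrak n\to\mathbb C[\partial]\to\mathbb C\to0$ to one factor at a time. By the Poincaré lemma the only cohomology is then $(\mathrm dc)^n$, which has total degree $2n$ and requires a totally symmetric colour tensor.

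It follows that for $k\le1$ the space $H^k$ is the cohomology of $(\mathbb C[x,\mathrm dx]\otimes\mathcal O,\mathrm d)$ in form degree $k+4$, with two exceptions. The class $\operatorname{tr}(\mathrm dc)^2$ is $(\mathsf s_0+\mathrm d)$-cohomologous to the non-zero primary $\operatorname{tr}F\wedge F$, and removes it from $H^0$. The class $\operatorname{tr}(\mathrm dc)^3$ gives the cubic gauge anomaly in $H^1$, which is $\mathsf C$-odd.

Every state of $V$ has twist $\Delta-j-\bar j\ge1$. By the classification of unitary conformal representations [20], $\mathcal O$ is therefore a sum of generalised Verma modules and, for $n=2$, of conserved currents. The former are free over the translations and contribute only in form degree $4$. The latter are quotients of one such module by another, and contribute in degrees $3$ and $4$. This proves 1 and 2.

A generator acts at the point $x$ through its conjugate by a translation, so $C_2$ acts through its action on $\mathcal O$. For a superconformal primary with $\mathfrak{so}(6)$ highest weight $(l_1,l_2,l_3)$, it is proportional to [19]
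$$\Delta(\Delta+4)+2j(j+1)+2\bar j(\bar j+1)-l_1(l_1+4)-l_2(l_2+2)-l_3^2 .$$
The inequality $\Delta\ge l_1+l_2+|l_3|$ holds letter by letter. Hence the expression vanishes only if $j=\bar j=l_2=l_3=0$ and $\Delta=l_1$, that is, for the $n$-th power of one complex scalar. ∎

## 3. Anomalous Ward identities

Let $\Gamma$ be a graph without self-loops, with a letter at each half-edge. Antifields do not propagate. The product of free propagators along the edges extends to a distribution $t_\Gamma$ in the positions of the vertices, with the following properties [21]:

- **(T1)** Where the vertices split into two groups at distinct points, $t_\Gamma$ is the product of the amplitudes of the groups and the connecting propagators.
- **(T2)** It is covariant under Euclidean motions and graph isomorphisms, homogeneous up to logarithms, and compatible with total derivatives at each vertex.
- **(T3)** Colour and R-symmetry indices are contracted along the edges.
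- **(T4)** It factorises over connected components and at cut vertices.

One obtains (T4) by using the product as a definition, and extending only the amplitudes of 2-connected graphs. Summing over graphs defines renormalised products $\mathcal T$ of compactly supported local functionals, with $\mathcal T_1=\mathrm{id}$.

**Theorem 2.** *There is a map $\mathcal M(F)=\mathsf s_0F+\frac12(F,F)+\sum_\Gamma\hbar^{\ell(\Gamma)}m_\Gamma(F,\dots,F)$ such that*
$$\mathsf s_0\mathcal T\big(e_\otimes^{-F/\hbar}\big)=-\hbar^{-1}\mathcal T\big(\mathcal M(F)\otimes e_\otimes^{-F/\hbar}\big),\qquad \mathcal M'(F)[\mathcal M(F)]=0. \tag{5}$$
*The sum runs over 2-connected graphs with $\ell(\Gamma)\geq1$ loops, and includes symmetry factors. Each $m_\Gamma$ is supported on the total diagonal, preserves weights and has property (T3).*

*Remark.* The identities (5) are the Euclidean form of the anomalous Ward identity and its consistency condition [10, 11]; see also [22]. We apply the argument of [11, Theorems 3 and 7] to each graph separately. Since the $m_\Gamma$ are differential operators, $\mathcal M$ and the second identity extend to polynomial coefficients, and to one argument that is an operator at the origin.

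*Proof.* We construct $m_\Gamma$ such that
$$t_\Gamma\circ\mathsf s_0+\sum_\gamma t_{\Gamma/\gamma}\circ m_\gamma=0, \tag{6}$$
where $\gamma$ runs over the subgraphs induced by at least two vertices. The $\mathsf s_0$-variation of a propagator is a $\delta$ distribution, so for a single edge $m_\Gamma$ is the antibracket.

Assume (6) for graphs with fewer vertices, and let $N_\Gamma$ be its left-hand side without the term $\gamma=\Gamma$. Near any point off the total diagonal, the vertices split into two groups at distinct points. There the subgraphs meeting both groups do not contribute, and $\mathsf s_0$ annihilates the connecting propagators. By (T1), $N_\Gamma$ is then a sum of products, each containing the left-hand side of (6) for one group. Thus $N_\Gamma$ is supported on the total diagonal, and we set $m_\Gamma=-N_\Gamma$. It inherits (T2) and (T3), and is homogeneous because of its support.

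If $\Gamma$ is disconnected or has a cut vertex, it is the union of two smaller graphs with at most one common vertex. By induction every contributing proper $\gamma$ lies in one of them, and (T4) gives $N_\Gamma=0$ in the same way.

Summing (6) gives the first identity in (5). Applying $\mathsf s_0$ again and using that $\mathcal M(F)$ is odd gives $\mathcal T(\mathcal M'(F)[\mathcal M(F)]\otimes e_\otimes^{-F/\hbar})=0$. The second identity follows order by order in $F$. ∎

**Theorem 3.** *If the linear transformation $X$ preserves $S_0$ and the propagators, then*
$$\mathcal T\big(\mathcal M'(F)[H_X]\otimes e_\otimes^{-F/\hbar}\big)=-\hbar\,X\,\mathcal T\big(e_\otimes^{-F/\hbar}\big). \tag{7}$$
*In particular, $\mathcal M'(F)[H_X]=XF$ for $X\in\mathfrak m$ and for rigid colour rotations. For $X=\mathrm D$, the difference of these two expressions is the generator of the renormalisation group.*

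*Proof.* Cut off $H_X$ with a function $f$ that equals $1$ near the support of $F$, and call the result $H$. Let $Z=\mathcal T(e_\otimes^{-F/\hbar})$. Since $H$ is linear in propagating fields, (T4) shows that $\mathcal T(H\otimes e_\otimes^{-F/\hbar})$ is $HZ$ plus the single contraction of $H$ with $Z$.

We apply $\mathsf s_0$. Its action on $Z$ is given by (5), and the variation of the propagator gives $\hbar XZ$. Its action on $H$ gives the terms of $\mathcal T(\mathsf s_0H\otimes e_\otimes^{-F/\hbar})$ with at most one contraction. The missing double contraction has a smooth kernel, because $\mathsf s_0H$ is supported where $\mathrm df\ne0$. By Green's formula this kernel is the $X$-variation of the propagator, so it vanishes. Comparison with the derivative of (5) in the direction $H$ gives (7). The last two claims follow because $\mathcal T$ commutes with $\mathfrak m$ and colour rotations, while its failure to commute with $\mathrm D$ defines the renormalisation group. ∎

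To count powers of $N$, we draw a product of $k$ traces as a sphere with $k$ holes, each edge as a ribbon, and the trace subtraction in an $SU(N)$ contraction as a tube. We say that a functional has *'t Hooft scaling* if its terms with $k$ traces carry factors $N^{1-k-2h}$ with $h\geq0$. By Euler's formula $\mathcal M$ preserves this property, with $h$ the genus of the surface.

We now use the known result that the $\beta$ function of the $\mathcal N=4$ theory with simple gauge group vanishes to all orders [23]. A proof that is independent of the regularisation is given in [24].

**Theorem 4.** *There is a solution $L=S_{\rm cl}-S_0+\text{counterterms}$ of*
$$\mathcal M(L)+d_{\mathfrak g}L=0. \tag{8}$$
*The counterterms are basic, $\mathsf C$-even, $\mathfrak m$-invariant, of weight zero and independent of the ghosts of $\mathfrak m$, and they have 't Hooft scaling.*

*Proof.* Assume that (8) holds below $\ell$ loops, and let $\mathcal A$ be the $\ell$-loop part of its left-hand side. By (4) and Theorem 3, $\mathcal A$ has all the properties listed for the counterterms. By (5) it is closed under the classical differential. Its part with the smallest number $n$ of letters is thus closed under the free differential, which preserves the trace structure and the power of $N$. It suffices to show that this part is exact.

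In ghost number at most $1$, $\mathcal F_n$ is a sum of copies of $\mathbb C[x]$, on which the translations have no higher cohomology. A primitive relative to $\mathfrak k$ can therefore be corrected to a primitive relative to $\mathfrak m$. Expanding in $\xi$, the obstructions lie in the $\mathsf C$-even part of $H^p(\mathfrak g,\mathfrak k;H^{1-p})$. By Theorem 1 only $p=1,2$ occur. Since $C_2$ acts as zero on Lie algebra cohomology, only half-BPS multiplets with even $n$ contribute.

For $p=2$ we must have $n=2$. This is the stress tensor multiplet, whose charges form the adjoint representation, so the obstruction is a first-order deformation of $\mathfrak g$. As $\mathfrak g_0$ is semisimple, only the bracket $\mathfrak g_+\times\mathfrak g_-\to\mathfrak r\oplus\mathfrak c$ can change. It has two invariant components. The Jacobi identity fixes their ratio and a rescaling fixes their size, so the deformation is trivial.

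For $p=1$ the obstruction is a cocycle $\omega\colon\mathfrak g\to H^0$ that preserves weights. It vanishes if it vanishes on the odd generators.

Let first $n\ge4$. Then $H^0$ is a sum of copies of $\mathbb C[x]$, and we may assume $\omega(\mathrm P)=0$. Hence $\omega(\mathrm Q)$ is translation invariant, and is the integral of an operator of dimension $\frac92$ in a four-dimensional representation of $\mathfrak r$. There is none in $\mathbf 4\otimes[0,4,0]$ or its conjugate, so $\omega(\mathrm Q)=\omega(\bar{\mathrm Q})=0$. Then $\omega(\mathrm S)$ and $\omega(\bar{\mathrm S})$ are integrals of operators of dimension $\frac72<n$, and vanish too.

Let now $n=2$, with superconformal primary $O$. All conformal primaries in the multiplet have dimension at most $4$ [19], so $\omega$ vanishes on generators of negative weight. By $\mathfrak k$-covariance,
$$\omega(\mathrm S)=b_+\!\int\mathrm Q^3O,\qquad \omega(\bar{\mathrm S})=b_-\!\int\bar{\mathrm Q}^3O,\qquad \omega(\mathrm D)=b_0\!\int\operatorname{tr}F_{\mu\nu}F^{\mu\nu}.$$
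Both $\int\mathrm Q^4O$ and $\int\bar{\mathrm Q}^4O$ are non-zero multiples of the last integral. The cocycle condition for $(\mathrm Q,\mathrm S)$ and $(\bar{\mathrm Q},\bar{\mathrm S})$ thus makes $b_\pm$ proportional to $b_0$.

By Theorem 3, the $\xi^{\rm D}$ component of $\mathcal A$ is the generator of the renormalisation group up to BRST-exact terms. This generator is exact below $\ell$ loops, where all Ward identities hold. Hence $b_0$ is proportional to the $\ell$-loop coefficient of the $\beta$ function, and all lower coefficients vanish. This leading coefficient is independent of scheme and gauge, and it is zero by [23, 24]. ∎

## 4. The planar spin chain

For a graded vector space $U$ let $T(U)=\bigoplus_nU^{\otimes n}$ be the open chains. A *density* is a homogeneous linear map $h\colon U^{\otimes m}\to U^{\otimes n}$ with $m,n\ge0$, and defines the operator
$$[h]=\sum_{i,j\ge0}1^{\otimes i}\otimes h\otimes1^{\otimes j}.$$
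We write $\langle h|$ for the part with $i=0$, and $|h\rangle$ for the part with $j=0$. The *local operators* $\mathcal L(U)$ are finite sums of $[h]$ at each order in $g$, and the *end terms* $\mathcal E(U)$ are such sums of $\langle h|$ and $|h\rangle$. Since $\langle h|=[h]-[1\otimes h]$, end terms are local, and they form an ideal in the Lie algebra $\mathcal L(U)$. Modulo end terms we can always assume $m,n\ge1$. When densities are summed around a long cyclic word, end terms drop out.

The *disc part* of a functional with 't Hooft scaling is its single-trace term of order $N^0$. Let $\mathcal F$ be the basic single-trace functionals with coefficients in $\mathbb C[[g]]$. For $w\in T(W)$ let $O_w=\operatorname{tr}(\chi w)$ at the origin, with a constant external matrix $\chi$. With $L$ from Theorem 4 and $F\in\mathcal F$, we define $\mathsf qF$, $\mathsf qw$ and $\rho(F)w$ as the disc parts of
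$$\mathcal M'(L)[F],\qquad \mathcal M'(L)[O_w]-g\,O_{[c,w]},\qquad \mathcal M''(L)[F,O_w]. \tag{9}$$
By (4) and Theorem 3, these expressions are invariant under constant shifts of $c$. They depend on the ghosts, $\mathsf q=\mathsf q(0)+\xi^a\mathsf q_a+\cdots$.

We call a family of homogeneous generators and functionals *small* if the sum of its positive weights is less than $2$. An identity holds *on small families* if the coefficient of $\xi^{a_1}\cdots\xi^{a_k}$ holds whenever the $a_j$, together with the functional argument, form a small family.

**Theorem 5.** *On words, $\mathsf q$ and $\rho(F)$ are local operators. On small families, the disc parts of (8) and (9) are sums over plane graphs that have all uncontracted letters on one face and disc parts as vertices. With $\mathsf q^+=\mathsf q+d_{\mathfrak g}$, we have on small families*
$$(\mathsf q^+)^2F=0,\qquad (\mathsf q^+)^2\in\mathcal E(W),\qquad [\mathsf q^+,\rho(F)]+\rho(\mathsf q^+F)\in\mathcal E(W). \tag{10}$$
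*At $g=0$, the operators $\mathsf q(0)$ and $\mathsf q_a$ are those of the classical free theory.*

*Remark.* The restriction to small families removes terms in which a double-trace operator acquires a vacuum value. It is the only place where multi-trace operators could affect the leading order in $N$.

*Proof.* Let $\Gamma$ be a single edge or 2-connected. If two traces at one vertex are both contracted, or if a 2-connected graph contains a trace subtraction, the surface has a handle. A trace subtraction in a single edge gives two traces. There remain two kinds of contributions to a disc part.

The first kind consists of the plane graphs in the statement. In the second kind, one vertex is a double trace $\operatorname{tr}w_1\operatorname{tr}w_2$, the letters of $w_1$ are uncontracted, and all other letters in the graph are contracted. This replaces $\operatorname{tr}w_2$ by a polynomial in $x$, whose degree is the total weight of the other vertices minus $[w_2]$. If $w_2$ is basic, then $[w_2]\ge2$, and the polynomial vanishes on small families.

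All multi-trace terms in $L$ and in (9) are basic, so only the first kind occurs, also when the maps (9) are composed. We now differentiate the second identity in (5), insert (8) and take disc parts. This gives $(\mathsf q^+)^2F=0$. It also gives the other two identities, up to the terms in which the first letter of $cw$ or the last letter of $wc$ is contracted. These are end terms.

In a 2-connected plane graph every face is bounded by a cycle. The outer face therefore meets the vertex $O_w$ in a single corner, which contains $\chi$ and all uncontracted letters of $w$. The contracted letters thus form one block of $w$; for a single edge this is trivial. The graph replaces this block by a word that does not depend on the remaining letters. Finitely many graphs contribute at each order in $g$ and $\xi$, so the operators are local.

At order $g^0$, a loop contribution to $\mathsf q_a$ contracts two letters with a bilinear vertex and replaces them by a polynomial in $x$. It vanishes because $a$ has weight less than $2$. ∎

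Let $\Lambda=\mathcal L(W)/\mathcal E(W)$, with differential $[\mathsf s_0,\cdot]$. We choose homogeneous, $\mathfrak r$-equivariant chain maps $\iota\colon V\to W$ and $p\colon W\to V$ that form a homotopy equivalence with $p\iota=1$. For an operator $X$ on $T(W)$ we set $\pi X=p^{\otimes}X\iota^{\otimes}$.

**Theorem 6.** *The map $\pi$ induces a Lie homomorphism $H^0(\Lambda)\to\mathcal L(V)/\mathcal E(V)$. After conjugating $\mathsf q$ and $\rho$ by exponentials of local operators of order $g$, we have $\mathsf q(0)=\mathsf s_0$ in $\Lambda$. These local operators are $\mathfrak r$-invariant, $\mathsf C$-even and of weight zero. The operators $J_a=\pi\mathsf q_a$ then satisfy*
$$[J_a,J_b]-J_{[a,b]}\in\mathcal E(V)\qquad(a,b\in\mathfrak g),$$
*and $\mathfrak r$ acts without corrections.*

*Remark.* This is the usual dynamic spin chain. The same densities give the planar action of $\mathfrak g$ on single-trace operators that are longer than the range of the interaction. We write $J_{\rm D}=D_0+D_{\rm an}$, where $D_0$ counts the classical dimension. By Theorem 3, $D_{\rm an}$ is the planar matrix of anomalous dimensions without wrapping terms.

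*Proof.* The complex $\mathcal H$ of densities on $W$ has cohomology only in ghost number zero, because $W$ is homotopy equivalent to $V$. Evaluation on the shortest words shows that $h\mapsto[h]$ is injective, so $\mathcal L(W)\cong\mathcal H$.

The kernel of the surjection $\mathcal H\oplus\mathcal H\to\mathcal E(W)$, $(h,k)\mapsto\langle h|-|k\rangle$, consists of the operators that act only at the left end and also only at the right end. On long words such an operator is a multiple of the identity, and the operators that vanish on long words form a copy of $\mathcal H$. So the kernel also has cohomology only in ghost number zero, and $H^k(\mathcal E(W))=0$ for $k\ge1$. Consequently $H^1(\Lambda)=0$, and every class in $H^0(\Lambda)$ has a representative that commutes exactly with $\mathsf s_0$.

On such representatives, $\pi$ is the induced map on $H(T(W))=T(V)$, which is multiplicative. Moreover, $\pi$ preserves local operators and end terms and annihilates commutators with $\mathsf s_0$. This proves the first claim.

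By (10), the leading term of $\mathsf q(0)-\mathsf s_0$ is a cocycle in $\Lambda$. It is exact, so a conjugation removes it, and we iterate. Averaging gives the stated symmetries of the conjugation.

The terms of (10) of first and second order in $\xi$ now give the commutation relations for all pairs except $(\mathrm K,\mathrm K)$, which is not small. This last relation follows from the Jacobi identity, since $\mathrm K$ is a bracket of $\mathrm S$ and $\bar{\mathrm S}$. The claim about $\mathfrak r$ follows from Theorem 3. ∎

## 5. Yangian generators

We choose densities $j_a$ for the $J_a$ with $m,n\ge1$, preserving all symmetries mentioned in Theorem 6. Following [25], bilocal operators are defined by
$$[h|k]=\sum_{i,j,l\ge0}1^{\otimes i}\otimes h\otimes1^{\otimes j}\otimes k\otimes1^{\otimes l},\qquad J_{a\wedge b}=[j_a|j_b]-(-1)^{|a||b|}[j_b|j_a].$$
The *boundary terms* $\mathcal I$ are spanned by the products $ee'$ and $eJ_a$ with $e,e'\in\mathcal E(V)$. They act at the ends of the chain, possibly multiplied by one superconformal generator, and they include $\mathcal E(V)$.

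In a commutator of $[l]$ with $[h|k]$, the terms where $l$ overlaps neither density cancel, and those where it overlaps both are local. Furthermore, $[h\otimes1-h\,|\,j_b]$ is local and $[1\otimes h-h\,|\,j_b]$ lies in $\mathcal I$, and similarly in the second slot. It follows for $r\in\Lambda^2\mathfrak g$ that
$$[J_a,J_r]-J_{a\cdot r}\in\mathcal L(V)+\mathcal I,\qquad [\mathcal E(V),J_r]\subset\mathcal I,\qquad [J_a,\mathcal I]\subset\mathcal I. \tag{11}$$
Hence $\mathcal B=(J_{\Lambda^2\mathfrak g}+\mathcal L(V)+\mathcal I)/\mathcal I$ is a $\mathfrak g$-module under commutators.

We now fix the commuting R-symmetry generators $R_1=E_{13}$ and $R_2=E_{14}$, and set
$$r=R_1\wedge R_2,\qquad B=[R_1|R_2]-[R_2|R_1],$$
acting on $T(W)$ or on $T(V)$. The centraliser $\mathfrak z$ of $R_1$ and $R_2$ contains
$$\mathfrak c,\qquad E_{1\alpha},\quad E_{2\alpha},\qquad E_{\alpha2},\quad E_{\alpha3},\quad E_{\alpha4}. \tag{12}$$
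If a density $h$ commutes with $R_1$ and $R_2$, then $[B,[h]]$ is local, and $[B,\langle h|]$ and $[B,|h\rangle]$ are end terms. On a trace that is invariant under $R_1$ and $R_2$ we define $\tau\operatorname{tr}w=\operatorname{tr}Bw$, with $w$ cyclically symmetrised.

**Theorem 7.** *Restrict $\xi$ to $\mathfrak z$, and let $L$ denote its disc part. Then $\tau L$ is basic and $\mathsf C$-odd. Before the conjugation of Theorem 6, and to first order in $\xi$,*
$$\mathsf q^+\tau L=0,\qquad [\mathsf q,B]+\rho(\tau L)=0. \tag{13}$$

*Remark.* This is Filk's argument [13], applied to the anomalies $m_\Gamma$. It only requires that the vertices are invariant under $R_1$ and $R_2$. The generators in $\mathfrak z$ may act non-linearly.

*Proof.* Since $L$ is $\mathfrak r$-equivariant, all its restricted vertices are invariant under $R_1$ and $R_2$. Consider one of the plane graphs of Theorem 5, and let $z=(z^1,z^2)$ be the action of $(R_1,R_2)$ on a leg. All these operators commute. On the amplitude, their sum vanishes at each vertex by invariance, and on each edge by (T3). At the vertex $O_w$ we assign to $\chi$ minus the sum over $w$.

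We cut the outer face along the uncontracted legs. By planarity, we can assign a pair $\eta$ of operators to each resulting region such that $z$ is the jump of $\eta$ across a leg. At a vertex with cyclically ordered legs,
$$\sum_{i<j}\big(z_i^1z_j^2-z_i^2z_j^1\big)=\sum_i\big(\eta_{i-1}^1\eta_i^2-\eta_{i-1}^2\eta_i^1\big).$$
In the sum over all vertices the two ends of each edge cancel. What remains is the same expression for the uncontracted legs. Thus applying $\tau$ to the result of a graph is the same as applying it to one vertex at a time. Used on (8) and on $\mathsf qw$, this gives (13).

Reversal of words changes the sign of $B$, so $\tau L$ is $\mathsf C$-odd. Finally, $\tau$ annihilates invariant words with only two charged letters, so $\partial_\theta\tau L=g\,\tau H_\theta=0$. ∎

**Theorem 8.** *There are local operators $[\hat\jmath_a]$, formal power series in $g$ and linear in $a\in\mathfrak g$, such that the operators*
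$$\hat J_a=J_{\delta(a)}+[\hat\jmath_a]$$
*are $\mathsf C$-odd, have the weight of $a$, and satisfy*
$$[J_a,\hat J_b]-\hat J_{[a,b]}\in\mathcal I\qquad(a,b\in\mathfrak g). \tag{14}$$
*In particular, $[D_{\rm an},\hat J_a]\in\mathcal I$ to all orders in the coupling.*

*Remark.* At $g=0$, the operators $J_{\delta(a)}$ are the level-one generators of [4]. The boundary terms in (14) are $\mathsf C$-odd, so they are differences between the two ends of the chain, as at one loop. The proof uses the number of supersymmetries in the cancellation $2+2-4=0$ in (18).

*Proof.* We first construct a space that contains both bilocal operators and deformations of the action. On $\mathcal N=\mathcal F\oplus\Lambda$ set
$$\mathsf Q(F,X)=\big(\mathsf qF,\ [\mathsf q,X]+\rho(F)\big),$$
where the conjugation of Theorem 6 has been performed. By (10), $(\mathsf Q+d_{\mathfrak g})^2=0$ on small families. The first-order terms $\mathsf Q_a$ thus act on $H^0(\mathcal N)$, taken at $\xi=0$. They satisfy the commutation relation for $a,b$ on every class that forms a small family with $a,b$.

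From now on we keep only $\mathsf C$-odd elements of weight less than $2$, and define
$$\mathcal X=\big(H^0(\mathcal N)\oplus\mathcal B\big)\big/\big\{\big((0,X),-\pi X\big):X\in H^0(\Lambda)\big\}.$$
Traces of two letters are $\mathsf C$-even. Theorem 1 therefore gives $H^{-1}(\mathcal F,\mathsf s_0)=0$ in the odd sector, and order by order in $g$ also $H^{-1}(\mathcal F,\mathsf q)=0$. The long exact sequence of $\mathcal N$ then shows that
$$0\to\mathcal B\to\mathcal X\to H^0(\mathcal F,\mathsf q) \tag{15}$$
is exact. Its maps commute with the generators.

Replacing two generators by their bracket does not increase the sum of positive weights. Hence a small word in the generators, applied to an element of $\mathcal X$ of weight zero, can be reordered exactly as in $U(\mathfrak g)$. All words that we apply in $\mathcal X$ below are small.

*The twist.* The conjugation of Theorem 6 is $\mathfrak r$-invariant, so it changes $B$ into $B+X_0$ with a local $X_0$. Equation (13) becomes
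$$(\mathsf Q+d_{\mathfrak g})(\tau L,X_0)=\big(0,-[\mathsf q,B]\big).$$
At $\xi=0$ the right-hand side vanishes in $\mathcal N$, because $\mathsf q(0)$ is $\mathsf s_0$ plus an $\mathfrak r$-invariant end term. So $\nu=(\tau L|_{\xi=0},X_0)$ is a cocycle. At first order we obtain $a\cdot\nu=(0,-[\mathsf q_a,B])$ in cohomology for $a\in\mathfrak z$. Since $\pi[\mathsf q_a,B]=[J_a,B]$ in $\mathcal B$, the element
$$v=(\nu,B)\in\mathcal X$$
is annihilated by $\mathfrak z$. It depends linearly and $\mathfrak r$-equivariantly on $r$. It is therefore a highest-weight vector for the representation $\mathbf{45}$ of $\mathfrak r$, with $\mathfrak r$-weight $(2,0,-1,-1)$.

*The descendant.* We set
$$u=2E_{31}+E_{32}E_{21}-\sum_\alpha E_{3\alpha}E_{\alpha1},\qquad y=uv. \tag{16}$$
In $\Lambda^2\mathfrak g$, the relations (1) give
$$\begin{aligned}
E_{31}\,r&=(E_{33}-E_{11})\wedge E_{14}+E_{13}\wedge E_{34},\\
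E_{32}E_{21}\,r&=(E_{33}-E_{22})\wedge E_{14}+E_{13}\wedge E_{34}-E_{12}\wedge E_{24},\\
E_{3\alpha}E_{\alpha1}\,r&=(E_{33}+E_{\alpha\alpha})\wedge E_{14}+E_{13}\wedge E_{34}-E_{1\alpha}\wedge E_{\alpha4}.
\end{aligned}$$
Using $\sum_IE_{II}=0$ and (2), we obtain
$$u\,r=-\delta(E_{14}). \tag{17}$$

The element $u$ commutes with $\mathfrak c$ and $E_{34}$, so these annihilate $y$. Using (12) and listing the contributions of the three terms of $u$, we find
$$\begin{aligned}
E_{12}\,y&=(-2+2-0)\,E_{32}v=0,&\qquad E_{23}\,y&=(2+2-4)\,E_{21}v=0,\\
E_{2\beta}\,y&=(0-1+1)\,E_{3\beta}E_{21}v=0,&\qquad E_{\beta2}\,y&=(0+1-1)\,E_{32}E_{\beta1}v=0.
\end{aligned} \tag{18}$$
Thus $y$ is a highest-weight vector of $\mathfrak r$-weight $(1,0,0,-1)$ in a finite-dimensional representation of $\mathfrak r$, which is the adjoint $\mathbf{15}$. In particular, $E_{32}y=0$. Taking commutators, $y$ is also annihilated by all $E_{i\beta}$ with $i\neq4$ and all $E_{\beta i}$ with $i\ne1$. It obeys the same highest-weight conditions as $E_{14}\in\mathfrak g$.

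*Absence of an anomaly.* Let $o$ be the image of $y$ in $H^0(\mathcal F,\mathsf q)$, and assume $o\ne0$. It then has a representative whose leading coefficient in $g$ defines a non-zero class $o_0\in H^0(\mathcal F,\mathsf s_0)$. Because $H^{-1}(\mathcal F,\mathsf s_0)=0$, a $\mathsf q$-exact functional of order $g^k$ has a primitive of order $g^k$. Hence $o_0$ obeys the same highest-weight conditions as $y$, now for the free action of $\mathfrak g$.

It follows that $C_2o_0=0$, since $C_2$ vanishes on the adjoint representation. By Theorem 1, $o_0$ comes from half-BPS multiplets with odd $n\geq3$. It is invariant under translations and rotations and has weight zero. So it is the integral of a scalar operator of dimension $4$ in the $\mathbf{15}$.

This forces $n=3$, and the operator must be a $\mathrm Q^2$ or $\bar{\mathrm Q}^2$ descendant of the primary $[0,3,0]$. The Young diagram of this self-conjugate representation is $(3,3)$. The diagram of the adjoint with two more boxes is $(3,2,2,1)$, which does not contain $(3,3)$. Thus there is no such operator, and $o=0$.

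By (15), we conclude that $y\in\mathcal B$. By (11) and (17), it is $-J_{\delta(E_{14})}$ plus a local operator.

*The adjoint representation.* Let $Y$ be the submodule of the $\mathfrak g$-module $\mathcal B\oplus\mathfrak g$ generated by $\tilde y=(-y,E_{14})$. Its projection to the simple module $\mathfrak g$ is surjective, and we show that the kernel $Y^0$ vanishes.

We grade $Y$ and $\mathfrak g$ by the eigenvalues of $E_{11}-E_{44}$. The generators of positive degree annihilate $\tilde y$, and those of degree zero act on it by scalars. Hence $Y$ has degrees at most $2$. It is one-dimensional in degree $2$, and in degree $1$ its dimension is at most that of $\mathfrak g$. The projection is therefore bijective in positive degrees, and by Weyl reflection also in negative degrees. So $Y^0$ lies in degree zero. It is annihilated by the generators of degree $\pm1$, which generate $\mathfrak g$, and thus consists of invariants.

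The elements of degree zero are obtained from $U(\mathfrak r)\tilde y$ with at most two odd generators. By complete reducibility under $\mathfrak g_0$, every element of $Y^0$ is then an $\mathfrak r$-singlet in the span of
$$\sum_\alpha E_{\alpha i}E_{j\alpha}\,U(\mathfrak r)\,u\,v.$$
These expressions are conformal singlets with at most two generators from each of $\mathfrak g_\pm$, and they consist of small words. After reordering, they lie in the image of an $\mathfrak r$-equivariant map
$$\Big(\bigoplus_{p\le2}\Lambda^p\mathfrak g_+\otimes\Lambda^p\mathfrak g_-\Big)^{\mathfrak c}\otimes\mathbf{45}\longrightarrow\mathcal X .$$
As a representation of $\mathfrak r$, the first factor is
$$\mathbf 1\oplus(\mathbf 4\otimes\bar{\mathbf 4})\oplus(\mathbf{10}\otimes\overline{\mathbf{10}})\oplus(\mathbf 6\otimes\mathbf 6).$$
It contains only $\mathbf 1$, $\mathbf{15}$, $\mathbf{20}'$ and $\mathbf{84}$. Its product with the $\mathbf{45}$ therefore has no singlet, and $Y^0=0$.

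Consequently $Y$ is the graph of an equivariant map $\mathfrak g\to\mathcal B$, $a\mapsto\hat J_a$, which is (14). Modulo local operators, this map and $a\mapsto J_{\delta(a)}$ are both equivariant and agree on $E_{14}$, so they agree everywhere. Finally, $[D_0,\hat J_a]=\hat J_{[\mathrm D,a]}$ by homogeneity. Subtracting this from (14) for the dilatation gives $[D_{\rm an},\hat J_a]\in\mathcal I$. ∎

## 6. Summary and Outlook

We have constructed the planar spin chain of $\mathcal N=4$ super-Yang–Mills theory from the anomalous Ward identities of renormalised perturbation theory. It carries level-one Yangian generators at every order in the 't Hooft coupling. They form the adjoint representation of the corrected superconformal algebra, and commute with the dilatation operator up to boundary terms. The one-loop result of [4], and its two-loop extensions in closed sectors [5], thereby extend to all orders and all fields.

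The bilocal operator $B$ is not itself conserved, but its failure to be conserved is exactly a local deformation of the action. The descendant (16) of this deformation would be a marginal operator that does not exist, and the same descendant of $B$ is a level-one generator. No loop integral has to be evaluated beyond what enters the vanishing of the $\beta$ function.

The statements concern formal power series and chains that are longer than the interaction range, so wrapping effects are not covered. We have not proved the Serre relations, which involve commutators of two level-one generators, and we have not constructed the commuting local charges. Both would be steps towards a derivation of the asymptotic Bethe ansatz from the gauge theory. It would also be interesting to apply the same descendant to colour-ordered correlation functions, where it should lead to identities of the kind proposed in [9].
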